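\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}

\begin{document}

\title{The singular set of melting ice in the two-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the singularities of the two-phase Stefan problem in the melting regime, with no flatness, symmetry or smallness assumption. The free boundary is smooth except where the ice has zero density. The exceptional set has parabolic dimension at most $n-1$, which is optimal. In $\R^3$ the free boundary is smooth for almost every time.
\end{abstract}

\maketitle

\section{Introduction}

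The subject of this paper is the free boundary $\Gamma=\{u=0\}$ in the two-phase Stefan problem
\begin{equation}\label{SP}\begin{cases}
u_t=\Delta u &\text{in $\{u>0\}$,}\\
\kappa u_t=\Delta u &\text{in $\{u<0\}$,}\\
\mathcal V=|\nabla u^+|-|\nabla u^-| &\text{on $\Gamma$,}
\end{cases}\end{equation}
posed in an open subset of $\R^n\times\R$, $n\ge2$.

Here $u$ is the temperature, $\{u>0\}$ is the water, $\{u<0\}$ is the ice, and $\mathcal V$ is the normal speed at which the water advances. We take $0<\kappa\le1$. This includes the model case $\kappa=1$ and the physical one, since heat diffuses faster in ice than in water. The interface may change topology, so \eqref{SP} is understood in the weak form
\begin{equation}\label{weak}
\p_t(\beta(u)+\chi)=\Delta u,\qquad \beta(s):=s^+-\kappa s^-,\qquad 1_{\{u>0\}}\le\chi\le1_{\{u\ge0\}}.
\end{equation}
Weak solutions exist for all times, obey a comparison principle \cite{F}, and are continuous \cite{CE}. One would like to know where $\Gamma$ is smooth and what happens elsewhere.

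When $u^-\equiv0$ the answer is known. The time integral of $u$ solves an obstacle problem, and Caffarelli \cite{C1} showed that $\Gamma$ is regular wherever the ice has positive density. The singular points were studied in \cite{W,C5,M,B}. Figalli, Ros-Oton and Serra \cite{FRS} proved that they form a set of parabolic dimension at most $n-1$, and that in $\R^3$ almost every time is regular.

With two phases this reduction is lost, and the regularity theory has been perturbative. Athanasopoulos, Caffarelli and Salsa treated free boundaries which are Lipschitz and nondegenerate \cite{ACS1}, or flat \cite{ACS2}, and Koch \cite{K} obtained higher regularity. Choi and Kim \cite{CK} considered short times. De Silva, Forcillo and Savin \cite{DFS} gave a linearization approach to flat one-phase solutions, and the corresponding linear problem with two phases is analyzed in \cite{FGJ}. These results do not say which points of a weak solution are flat. Radial singularities were recently classified by Kriventsov and Weiss \cite{KW}. We know of no bound on the dimension of the singular set without symmetry.

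We prove the two-phase counterparts of the one-phase results just quoted, for ice which is being heated. Some hypothesis is necessary, because the stationary solution $x_1x_2$ is singular at all times. Ours goes back to Nochetto \cite{N}. Its role is similar to that of mean convexity in White's theory of mean curvature flow \cite{Wh}.

\begin{defn}
A continuous weak solution $u$ is a \emph{melting solution} if $\{u=0\}$ has empty interior and, locally, $|\nabla u|\le Lu_t$ in the sense of distributions for some constant $L$.
\end{defn}

A point of $\Gamma$ is \emph{regular} if, near it, $\Gamma$ is a smooth graph in a space direction and $u$ is smooth up to $\Gamma$ from both sides. The other points form the closed \emph{singular set} $\mathcal S$. Our main result is the following.

\begin{thm}\label{Main}
Let $u$ be a melting solution of \eqref{SP}.

a) A point $(x_0,t_0)\in\Gamma$ is singular if and only if $\{u(\cdot,t_0)<0\}$ has density zero at $x_0$.

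b) Locally, the space projection of $\mathcal S$ lies in a $C^1$ hypersurface, and $\mathcal S$ has finite $(n-1)$-dimensional Hausdorff measure for the distance $|x-y|+|t-s|^{1/2}$.

c) The set of singular times has zero $\mathcal H^{\frac{n-1}2}$ measure. In particular, if $n\le3$ the whole free boundary is smooth for almost every time.
\end{thm}

The melting condition can be checked on the data, and it then persists through all singularities.

\begin{prop}\label{data}
Let $D$ be a smooth bounded domain and let $u_0\in C(\overline D)$ be positive on $\p D$. Assume that $\{u_0=0\}$ is a smooth hypersurface separating the two phases, that $u_0$ is smooth with $\Delta u_0>0$ in the closure of each phase, and that $|\nabla u_0^+|>|\nabla u_0^-|$ on $\{u_0=0\}$. Prescribe smooth boundary values which start from $u_0$ and have positive time derivative. Then the weak solution is a melting solution in $D\times(0,\infty)$.
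\end{prop}

These conditions are open, and they allow ice of any shape and any temperature. Indeed, let $E\Subset D$ be smooth and such that every component of $D\setminus E$ reaches $\p D$. For any $m>0$ we can solve $\Delta u_0=m$ off $\p E$, with $u_0=0$ on $\p E$ and $u_0$ a large constant on $\p D$. A spherical shell of ice in an annulus disappears along a sphere, so the dimension in b) cannot be lowered. We do not claim that the exponent in c) is optimal; a better one is known for one phase \cite{FRS}.

After a translation and a parabolic dilation, we assume from now on that $u$ is uniformly continuous in $B_4\times(-8L,8L)$, with $L\ge1$, $u(0,0)=0$, and
\begin{equation}\label{cone}
u(x+e,t)\le u(x,t+L|e|).
\end{equation}
If $u$ vanished at two points of a vertical line, it would vanish in the double cone between them. Hence $\Gamma$ is the graph of an $L$-Lipschitz \emph{melting time} $T(x)$, and $\{\pm u>0\}=\{\pm(t-T(x))>0\}$. This by itself gives no regularity of the level sets of $T$. We let $\Sigma$ be the set of $x$ with $(x,T(x))\in\mathcal S$, and
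$$w(x,t):=\int_{-8L}^tu^+(x,s)\,ds.$$
We denote by $\mathcal P$ the set of quadratic forms $p\ge0$ with $\Delta p=1$. Theorem \ref{Main} is deduced from a pointwise description of the singularities.

\begin{thm}\label{Main2}
For each $x_0\in\Sigma\cap\overline B_1$, with $t_0=T(x_0)$, there is $p_{x_0}\in\mathcal P$ such that
\begin{align}
u^-(x,t)&\le C_N(|x-x_0|+|t-t_0|)^N\quad\text{for every $N$,}\label{i}\\
w(x,t_0)&=p_{x_0}(x-x_0)+o(|x-x_0|^2),\label{ii}\\
T(x)&\le t_0+C|x-x_0|^2.\label{iii}
\end{align}
These estimates are uniform in $x_0$, and $p_{x_0}$ depends continuously on $x_0$.
\end{thm}

Thus every singularity is, to infinite order, a one-phase singularity.

The proof views the heat absorbed by the ice as an unknown additional latent heat $g(x)$. Then $w$ solves an obstacle problem with right-hand side $1+g$, where at first $g$ is only bounded. We show that $u^-$ is Lipschitz in space and time. This leaves two cases at a free boundary point. If $u^-$ grows linearly at all small scales, a Liouville theorem produces a planar blow-up, and the point is regular. Otherwise $g$ disappears in some blow-up, and the point is either regular or surrounded by thin ice. Thin ice loses its cold very fast, which gives \eqref{i}. Finally \eqref{iii} comes from an estimate on second differences of $w$ which requires no smoothness of $g$.

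Section 2 derives Theorem \ref{Main} from Theorem \ref{Main2}. Section 3 contains the estimates on $g$ and $u^-$. In Section 4 we state an improvement of flatness and deduce that flat points are regular; the improvement is proved in Section 5. Section 6 treats the points where $u^-$ grows linearly, and Section 7 proves Theorem \ref{Main2}. Some technical lemmas and the proof of Proposition \ref{data} are left to Section 8.

\section{From singular points to the singular set}

Here we assume Theorem \ref{Main2} and prove the main result.

\begin{proof}[Proof of Theorem \ref{Main}]
The ice has density $1/2$ at a regular point, and density zero at a singular point by \eqref{ii}. This is a).

Let $x,y\in\Sigma\cap\overline B_1$. By \eqref{iii},
\begin{equation}\label{quad}
|T(x)-T(y)|\le C|x-y|^2.
\end{equation}
Since $w_t=u^+$ is small near $\Gamma$, we get $w(y,T(x))=o(|x-y|^2)$. Then \eqref{ii} gives $D^2p_x\,(y-x)=o(|y-x|)$ uniformly. Whitney's theorem provides a $C^1$ vector field which vanishes on $\Sigma\cap\overline B_1$ and has differential $D^2p_x\ne0$ there. Thus $\Sigma$ lies locally in a $C^1$ hypersurface. By \eqref{quad}, the parabolic distance on $\mathcal S$ is comparable to $|x-y|$, and b) follows.

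For c), let $d=n-1$ and use coordinates to regard a piece of $\Sigma$ as a compact set $A\subset\R^d$. By \eqref{quad}, $T$ maps null subsets of $A$ to $\mathcal H^{d/2}$-null sets. Let $x$ be a density point of $A$ and fix $k$. Any $y\in A$ close to $x$ can be joined to $x$ by $k$ steps in $A$ of length at most $2|x-y|/k$, so $|T(x)-T(y)|\le C|x-y|^2/k$. Vitali's covering lemma gives $\mathcal H^{d/2}(T(A))\le Ck^{-d/2}$, and we let $k\to\infty$.
\end{proof}

\section{The temperature of the ice}

In this section we find the equation for $w$ and show that $u^-$ is Lipschitz. Constants depending only on $n,\kappa,L,\|u\|_{L^\infty}$ are called universal.

The functions $u^\pm$ are continuous and solve a heat equation where they are positive. Therefore
$$\mu^+:=\Delta u^+-\p_tu^+,\qquad\mu^-:=\Delta u^--\kappa\p_tu^-$$
are nonnegative measures on $\Gamma$, and \eqref{weak} says that $\mu^+-\mu^-=\chi_t$. The measure $\chi_t$ is the image of Lebesgue measure under $x\mapsto(x,T(x))$. Since $u_t\ge0$, both $u$ and $u^+$ are subharmonic in $x$.

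\begin{lem}\label{prod}
If $x_0\in B_{7/2}$, $|t_0|\le5L$ and $r\le1/4$, then
$$\sup_{B_r(x_0)}u^+(\cdot,t_0)\,\cdot\sup_{B_r(x_0)}u^-(\cdot,t_0)\le Cr^2.$$
\end{lem}

\begin{proof}
We may take $r$ small. Since $\kappa\le1$ and $\p_tu^-\le0$, both $u^\pm$ are subcaloric. Let $\psi(x)$ be a cutoff equal to $1$ near $x_0$, and let $\gamma_t$ be the Gaussian measure given by the backward heat kernel with pole $(x_0,t_0+r^2)$. Caffarelli's monotonicity formula for subcaloric functions with disjoint supports \cite{C4}, in the local form of \cite{EP}, gives
$$\prod_\pm\int_{t_0-2r^2}^{t_0+r^2}\int|\nabla(\psi u^\pm)|^2\,d\gamma_t\,dt\le Cr^4.$$
Set $m^\pm(t):=\int\psi u^\pm d\gamma_t$. The covariance of $\psi u^+$ and $\psi u^-$ equals $-m^+m^-$. By the Gaussian Poincar\'e inequality, $m^+(t)m^-(t)\le Cr^2$ for some $t\in(t_0-2r^2,t_0-r^2)$. Subcaloricity gives $(m^\pm)'\le C$. The local maximum principle in $B_{2r}(x_0)\times(t_0-r^2,t_0]$ then bounds the two suprema by $Cm^\pm(t)+Cr^2$.
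\end{proof}

\begin{lem}\label{obst}
In $B_3$ we have $\mu^-=g(x)\chi_t$ with $0\le g\le C$, and
\begin{equation}\label{weq}
\Delta w-w_t=(1+g)\chi,\qquad\chi=1_{\{w>0\}}.
\end{equation}
Moreover, for $x_0\in B_{5/2}$, $t_0=T(x_0)$ and $r\le1/4$,
\begin{equation}\label{growth}
\frac{r^2}{2n}\le\sup_{B_r(x_0)}w(\cdot,t_0)\le Cr^2,\qquad|\{T<t_0\}\cap B_r(x_0)|\ge cr^n,
\end{equation}
\begin{equation}\label{nondeg}
u(x_0,t_0+r)\ge cr.
\end{equation}
\end{lem}

\begin{proof}
Testing the definition of $\mu^-$ on the interval $J=T(\overline B_{2r}(x_0))$, whose length is at most $4Lr$, we find
\begin{equation}\label{gest}
\mu^-(B_r(x_0)\times\R)\le\frac Cr\,\sup_{t\in J}\int_{B_{2r}(x_0)}u^-(\cdot,t).
\end{equation}
For $t\in J$, the subharmonic function $u(\cdot,t)$ vanishes at some $y\in\overline B_{2r}(x_0)$. So the average of $u^-$ on $B_{4r}(y)$ is at most that of $u^+$. By Lemma \ref{prod} it is at most $Cr$. Hence $g$ exists and is bounded, and \eqref{weq} follows by integrating in time.

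At time $t_0$ we have $1\le\Delta w\le C$ in $\{w>0\}$. As in the obstacle problem \cite{C5}, Harnack's inequality gives $w\le Cr^2$ and $|\nabla w|\le Cr$ in $B_r(x_0)$. The maximum principle for $w(\cdot,t)-|x-x_0|^2/2n$, with $t\downarrow t_0$, gives the lower bound. The density estimate follows from these bounds.

Finally, pick $y\in\overline B_{r/L}(x_0)$ with $w(y,t_0)\ge cr^2$. Since $t_0-T(y)\le r$, we have $u(y,t_0)\ge cr$, and \eqref{cone} gives \eqref{nondeg}.
\end{proof}

\begin{prop}\label{lip}
The function $u^-$ is Lipschitz in $B_{3/2}\times(-6L,6L)$, and $\Delta u^-\ge-C$ there.
\end{prop}

\begin{proof}
Fix $\tau$ small, and for $\rho\in[7/4,2]$ set
$$\Lambda(\rho):=\tau^{-1}\sup_{x\in B_\rho}u^-(x,T(x)-\tau),\qquad v(x,t):=u^-(x,t-\tau)-u^-(x,t)\ge0.$$
Let $\rho<\rho'$. In $B_{\rho'}$ the function $(v-\Lambda(\rho')\tau)^+$ vanishes for $t\ge T(x)$. It is therefore a subsolution of $\kappa v_t=\Delta v$, and its $L^1$ norm is at most $C\tau$. Thus
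\begin{equation}\label{vb}
v\le\Lambda'\tau\quad\text{in }B_{(\rho+\rho')/2}\times(-6L,6L),\qquad\Lambda':=\Lambda(\rho')+C(\rho'-\rho)^{-n-2}.
\end{equation}

Take $x_0\in B_\rho$, $t_0=T(x_0)$, and let $d$ be the distance from $x_0$ to $\{T\le t_0-2\tau\}$. By \eqref{growth},
\begin{equation}\label{dtau}
d^2\le4n\tau\sup_{B_d(x_0)}u^+(\cdot,t_0).
\end{equation}
Let $K$ be large. Since $u$ is uniformly continuous, $(Kd)^2\le\tau$ for $\tau$ small. If $2Kd\ge\rho'-\rho$, then trivially $u^-(x_0,t_0-\tau)\le C\tau(\rho'-\rho)^{-2}$.

Otherwise, Lemma \ref{prod} and \eqref{dtau} give $u^-(\cdot,t_0)\le CK^2\tau$ in $B_{Kd}(x_0)$. By \eqref{vb}, $u^-\le(2\Lambda'+CK^2)\tau$ in this ball for all $t\ge t_0-2\tau$. At these times, by \eqref{growth}, $u^-$ vanishes on a fixed fraction of $B_R(x_0)$ for each $R\in[2d,Kd]$. Iterating the weak Harnack inequality, we get
$$u^-(x_0,t_0-\tau)\le CK^{-\gamma}(2\Lambda'+CK^2)\tau,\qquad\gamma>0\text{ universal}.$$
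For $K$ large universal, we conclude that $\Lambda(\rho)\le\frac12\Lambda(\rho')+C(\rho'-\rho)^{-n-2}$. The standard iteration lemma gives $\Lambda(15/8)\le C$, independently of $\tau$. Then \eqref{vb} shows that $|\p_tu^-|\le C$. The remaining claims follow from \eqref{cone} and $\mu^-\ge0$.
\end{proof}

\section{Flat free boundaries}

We now state an improvement of flatness and use it to show that flat points are regular. We will need this at scales where nothing is known about the size or the time dependence of the two slopes. For this reason our notion of flatness involves only the level sets of $T$.

\begin{defn}
We say that $\Gamma$ is \emph{$\eps$-flat in $B_r(x_0)$} if there is a unit vector $\nu$ such that, for each $t\le T(x_0)$ and some $s(t)\in\R$,
$$\pm u(x,t)>0\quad\text{whenever}\quad x\in\overline B_r(x_0),\quad\pm\big((x-x_0)\cdot\nu-s(t)\big)\ge\eps r.$$
\end{defn}

\begin{prop}\label{flat}
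There are $\eps_0,r_0>0$, depending on $u$, with the following property. If $x_0\in\overline B_1$ and $\Gamma$ is $\eps_0$-flat in $B_r(x_0)$ for some $r\le r_0$, then $x_0\notin\Sigma$.
\end{prop}

\begin{prop}[Improvement of flatness]\label{imp}
Let $N=3n+10$. There are universal $\theta,\eps_*>0$ for which the following holds. Let $x_0\in B_{5/4}$, $\eps\le\eps_*$ and $R_0:=4\eps^{-2}r\le1/8$. Assume that $\Gamma$ is $\eps(R/r)^{1/8}$-flat in $B_R(x_0)$ for all $R\in[r,R_0]$, and that
\begin{equation}\label{small}
|u|\le\eps^N\quad\text{in }B_{R_0}(x_0)\times[T(x_0)-Lr,T(x_0)].
\end{equation}
Then $\Gamma$ is $\frac\eps2$-flat in $B_{\theta r}(x_0)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{flat}]
By continuity, $\Gamma$ is $2\eps_0$-flat in $B_{r/2}(x_1)$ for all $x_1$ near $x_0$. Set $r_*:=\eps_*^3r$ and $\eps(\rho):=\eps_*(\rho/r_*)^\alpha$, with $\alpha\le1/8$ so small that $\theta^\alpha\ge1/2$. We claim that $\Gamma$ is $\eps(\rho)$-flat in $B_\rho(x_1)$ for all $\rho\le r/2$.

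If $\eps_0$ is small, this holds for $\rho\ge\theta r_*$. Suppose it holds at all scales above some $\rho\le r_*$. Then $u^+(\cdot,T(x_1))$ is subharmonic and vanishes on a fixed fraction of the corresponding balls. Together with $u_t\ge0$ and Proposition \ref{lip}, this bounds $|u|$ in the cylinder of \eqref{small} at scale $\rho$ by
$$\omega(r)\big(\eps(\rho)^{-2}\rho/r\big)^\gamma\le\omega(r)(\rho/r_*)^{\gamma/2}.$$
Here $\gamma>0$ is universal and $\omega(0^+)=0$. This is less than $\eps(\rho)^N$ if $\alpha N\le\gamma/2$ and $r_0$ is small. Proposition \ref{imp} gives the claim at scale $\theta\rho$, and hence at all scales.

It follows that near $(x_0,T(x_0))$ each time slice of $\Gamma$ is a $C^{1,\alpha}$ graph in the direction $\nu$, with uniform bounds. By a barrier, the subharmonic function $u^+(\cdot,t)$ grows at most linearly from this graph. If $T(x)=t$ and $T>t-\tau$ in $B_d(x)$, then \eqref{growth} gives $d^2\le C\tau d$. So the speed is bounded, and $\Gamma$ is a graph in the direction $\nu$ which is Lipschitz in space and time. Also, \eqref{growth} and subharmonicity give $\fint_{B_\rho(x)}u^+(\cdot,t)\ge c\rho$ at each $(x,t)\in\Gamma$.

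Weak solutions are viscosity solutions, by comparison (see \cite{CS}). The theorem of \cite{ACS1} states that, for a viscosity solution with these last two properties, $\Gamma$ is $C^1$ and $u$ is $C^1$ up to $\Gamma$ from both sides. Both one-sided gradients are nonzero by Hopf's lemma, and such classical solutions are smooth by \cite{K}.
\end{proof}

\section{Proof of Proposition \ref{imp}}

We follow \cite{DFS} in linearizing around planes with time-dependent slopes; see also \cite{CG}. The use of all larger scales comes from \cite{CRS}, and the use of barriers with exponentially small lateral influence from \cite{KKV}. The term $\p_t\beta(u)$ will be treated as an error in $L^1$, which leaves us free to reparametrize time.

\medskip

{\bf Step 1 - Harmonic approximation.} Take $x_0=0$, and let $e_n$ be the direction of flatness at scale $r$. Set $v(x,t):=r^{-2}u(rx,t)$, and keep the names $T,\chi,g$ after this dilation. Let $I:=[T(e_n/4),T(0)]$. By \eqref{small} and the monotonicity in time, in $B_{4\eps^{-2}}\times I$ we have
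\begin{equation}\label{veq}
\Delta v^+=(1+g)\chi_t+e^+,\qquad\Delta v^-=g\chi_t+e^-,\qquad\int_I|e^\pm(x,t)|\,dt\le\eps^N.
\end{equation}
The functions $\int_Iv^\pm dt$ are nonnegative, have bounded Laplacian, and vanish somewhere in $B_1$. So they are at most $C\eps^{-4}$ in $B_{2\eps^{-2}}$.

For $t\in I$ let $s(t)$ be the least $s\in[0,1/4]$ with $T(se_n)=t$. Comparing the directions of flatness at consecutive dyadic scales, we obtain
$$\pm v(x,t)>0\quad\text{if}\quad\pm(x_n-s(t))\ge C\eps(1+|x|)^{9/8},\quad|x|\le2\eps^{-2}.$$
Let $V^\pm(\cdot,t)$ be the harmonic replacement of $v^\pm(\cdot,t)$ in $\{v^\pm>0\}\cap B_{\eps^{-2}}(s(t)e_n)$, extended by zero. It is nonnegative and subharmonic, and $|V^\pm-v^\pm|$ is bounded by the Green potential of $|e^\pm|$ in the ball. We apply Lemma \ref{harm}, and replace $V^\pm$ by $0$ at the times when its first alternative holds. This gives bounded functions $a^\pm(t)\ge0$ with
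\begin{equation}\label{Vapp}
|V^\pm-a^\pm(x_n-s)^\pm|\le C\eps a^\pm\ \text{ in }B_1,\qquad\|v^\pm-V^\pm\|_{L^1(B_1\times I)}\le C\eps^{n+6}.
\end{equation}
In $B_1$, $V^\pm$ is harmonic where $\pm(x_n-s)>C\eps$ and vanishes where $\pm(x_n-s)<-C\eps$.

Fix $0\le\psi\in C_c^\infty(B_1)$ with $\int\psi(x',x_n)\,dx'=1$ for $|x_n|\le1/2$. Then
$$\int V^\pm\Delta\psi\,dx=a^\pm(1+O(\eps)).$$
Since $v$ is subharmonic, $a^-/2-a^+\le C\|v-V^++V^-\|_{L^1(B_1)}$. We may therefore add nonnegative multiples of $(x_n-s)^\pm$ to $V^\pm$, keeping all the properties above, so that $\inf a^->0$ and $a^+\ge a^-/2$.

\medskip

{\bf Step 2 - Change of time.} We use $\int(a^++a^-)\,dt$ as the new time, and divide $v,V^\pm,e^\pm,a^\pm$ by $a^++a^-$. This preserves \eqref{veq}, \eqref{Vapp} and $\int v^+dt$. Now $I=[t_1,0]$, $a^++a^-=1$ and $a^+\ge1/3$.

Test \eqref{veq} with $\psi$ on $[t,0]$, and note that $\int_t^0\int\psi\chi_t=s(t)+O(\eps)$. Since $0\le g\le C$, we get
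\begin{equation}\label{time}
t_1\le-\frac15,\qquad|t|\le C(s(t)+\eps),\qquad s(t)=\bar s(t)+O(\eps),
\end{equation}
where $\bar s(t):=\int_t^0(a^+-a^-)$. Set $y:=x_n-\bar s(t)$ and $\mathcal A(z):=a^+z^+-a^-z^-$. By Step 1,
$$V^+-V^-=\mathcal A(y+\eps F)\quad\text{in }B_1,$$
where $|F|\le C$ and $F$ is harmonic in $x$ for $|y|>C\eps$.

\medskip

{\bf Step 3 - The linear problem.} Let $\delta$ be small, to be fixed before $\eps$. Let $F^\pm(x',t)$ be the restriction of $F$ to $\{y=\pm\delta\}$, multiplied by a cutoff which equals $1$ for $|x'|\le1/2$ and $0$ for $|x'|\ge3/4$. Then $|D^k_{x'}F^\pm|\le C_k\delta^{-k}$. We look for $\phi(x',z,t)$, continuous in $|z|\le\delta$ and harmonic in $0<|z|<\delta$, with
$$\phi(x',\pm\delta,t)=F^\pm,\qquad\eta_t=a^+\phi_z(x',0^+,t)-a^-\phi_z(x',0^-,t),\qquad\eta:=\phi(x',0,t),$$
and $\eta=0$ at $t=-1/5$. After a Fourier transform in $x'$ this becomes
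$$\hat\phi=\frac{\hat\eta\sinh(|\xi|(\delta-|z|))+\hat F^\pm\sinh(|\xi||z|)}{\sinh(|\xi|\delta)}\quad\text{for }\pm z\ge0,$$
$$\hat\eta_t=-|\xi|\coth(|\xi|\delta)\Big(\hat\eta-\frac{a^+\hat F^++a^-\hat F^-}{\cosh(|\xi|\delta)}\Big).$$
Thus $|\hat\eta(\xi,t)|\le\sup_{t,\pm}|\hat F^\pm(\xi,t)|$. It follows that, on each side of $z=0$, the space derivatives of $\phi$ and of $\eta_t$ up to order three are bounded by $\delta^{-q}$, with $q=q(n)$.

To localize we use
$$\Xi:=P(x',t)\Big(2-\frac{|z|}\delta-\frac{z^2}{2\delta^2}\Big),\qquad P:=e^{-t/4\delta}+\sum_{i<n}\cosh\frac{x_i}{4\delta}.$$
It satisfies $\Xi\ge P/2$, and it is a strict supersolution:
$$\Delta\Xi\le-\frac P{2\delta^2}\ \text{ for }z\ne0,\qquad\Xi_t-a^+\Xi_z(0^+)+a^-\Xi_z(0^-)\ge\frac P{2\delta}\ \text{ on }z=0.$$
With $\mu:=e^{-1/(80n\delta)}$ we have $\mu\Xi\gg\delta^{-q}$ if $|x'|\ge1/4$ or $t\le-1/10$.

\medskip

{\bf Step 4 - Comparison.} Define
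$$\bar\phi:=\phi+\mu\Xi,\quad\bar z:=y+\eps\bar\phi(x',0,t),\quad\bar v:=\mathcal A\big(y+\eps\bar\phi(x',\bar z,t)\big),\quad\bar\chi:=1_{\{\bar z>0\}}.$$
The argument of $\mathcal A$ is $\bar z(1+O_\delta(\eps))$, so $\bar v$ has the sign of $\bar z$. Where $\pm\bar z>0$ we have $\Delta\bar v=\eps a^\pm(\Delta\bar\phi+O_\delta(\eps))\le0$. On $\{\bar z=0\}$, the measure $\bar\chi_t-\Delta\bar v$ is a positive multiple of
$$a^+-a^-+\eps\bar\phi_t-\big[a^+(1+\eps\bar\phi_z(0^+))-a^-(1+\eps\bar\phi_z(0^-))\big]|\nabla\bar z|^2\ge\eps\mu-O_\delta(\eps^2).$$
Hence $\bar\chi_t\ge\Delta\bar v$ for $\eps$ small.

We work in $\{|x'|<1/2,\ |y|<\delta-c_\delta,\ t>-1/5\}$, with $c_\delta$ small. Consider the part where $|x'|\ge1/4$, or $|y|\ge\delta-2c_\delta$, or $t\le-1/10$. There $\bar\phi(x',\bar z,t)\ge F$ and $\bar\chi\ge\chi$, and in particular $\bar v\ge V^+-V^-$. We apply Lemma \ref{kato} with the test function $\psi_0(x',y)(2-|x|^2)$, where $\psi_0$ is a cutoff equal to $1$ on $\mathcal C:=\{|x'|\le1/4,\ |y|\le\delta-2c_\delta\}$. By \eqref{veq} and \eqref{Vapp},
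\begin{equation}\label{up}
\sup_t\int_{\mathcal C}(\chi-\bar\chi)^+dx+\iint_{\mathcal C}(v-\bar v)^+\,dx\,dt\le C_\delta\eps^{n+6}.
\end{equation}
In the same way $\phi-\mu\Xi$ defines $\underline z$ and a subsolution $\underline v$, with
\begin{equation}\label{low}
\iint_{\mathcal C}(\underline v-v)^+\,dx\,dt\le C_\delta\eps^{n+6}.
\end{equation}

\medskip

{\bf Step 5 - Conclusion.} Let $\theta:=\delta^{q+1}$, $d:=\mu\eps$, $x\in\overline B_\theta$ and $t\in[-\delta/4,0]$.

If $\bar z(x,t)\le-d$, then $T(x)>t$. Otherwise the density bound in \eqref{growth} would give $\int_{\mathcal C}(\chi-\bar\chi)^+\ge cd^n$, against \eqref{up}.

If $\underline z(x,t)\ge d$, then $T(x)<t$. Indeed, $\int_{t-d/8}^t\underline v\,dt\ge cd^2$ in $B_{d/4}(x)$, because $a^+\ge1/3$. If $T(x)\ge t$, then \eqref{growth} gives $\int_{t-d/8}^tv^+(\tilde x,\cdot)\le C|\tilde x-x|^2$. The left side of \eqref{low} would then be at least $cd^{n+2}$, which is false for $\eps$ small.

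By \eqref{time}, the free boundary meets $\overline B_\theta$ only when $|t|\le C\theta$. At these times we have shown that, in $\overline B_\theta$, the phases are separated by a strip of width $C\eps(\mu+\delta^{-q}\theta^2)$ around the plane
$$x_n+\eps\nabla\eta(0,0)\cdot x'=\bar s(t)-\eps\eta(0,t).$$
For $\delta$ small universal, this width is less than $\eps\theta/2$. \qed

\section{Points where both phases are nondegenerate}

In this section we rule out singularities in which both phases take part. Set
$$b(x_0,r):=\frac1r\sup_{B_r(x_0)}u^-(\cdot,T(x_0)).$$

\begin{prop}\label{two}
If $x_0\in\overline B_1$ and $b(x_0,r)\ge c_0>0$ for all small $r$, then $x_0\notin\Sigma$.
\end{prop}

The monotonicity formula only shows that the ice is close in measure to a half-space at the single time $T(x_0)$. This does not exclude a bump, or thin pieces of ice, vanishing exactly at that time. We deal with them by enlarging a cone of monotonicity, using the sup-convolutions of \cite{C3,ACS1}. No Lipschitz graph in space is available, so we use $w$ as a barrier in place of the boundary Harnack inequality, an idea from \cite{C2}. Constants below may depend on $c_0$.

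\begin{proof}
{\bf Step 1 - Blow-ups.} Move $(x_0,T(x_0))$ to the origin and consider
$$u_r:=r^{-1}u(rx,rt),\qquad w_r:=r^{-2}w(rx,rt),\qquad T_r:=r^{-1}T(rx).$$
By Lemma \ref{prod}, $u_r^+\le C|x|$ for $t\le0$. Along subsequences, $w_r,u_r^-,T_r$ converge locally uniformly to $W,U^-,T_\infty$ for $t\le0$, and $u_r\to U$ a.e.\ by \eqref{cone}. We define $U^+$ at every point as the left time derivative of $W$, which is convex in $t$. Then $U$ satisfies \eqref{cone}, and
$$\{U>0\}=\{W>0\}=\{t>T_\infty\},\qquad\p_t1_{\{t>T_\infty\}}=\Delta U,$$
where we used \eqref{nondeg}. In $\{W>0\}$ we have $\Delta U=0$ and $\Delta W\ge1$. The functions $U^-(\cdot,t)$ and $W(\cdot,t)-W(\cdot,t')$, $t'<t$, are subharmonic. The family $\mathcal B$ of these limits is compact and invariant under $U\mapsto R^{-1}U(Rx,Rt)$. We write
$$D_s:=s^{-1}\big(W(\cdot,0)-W(\cdot,-s)\big).$$

\medskip

{\bf Step 2 - A half-space of ice.} Let $v_1,v_2\ge0$ be continuous and subharmonic in $\R^n$, with $v_1v_2=0$. Then $J(R):=R^{-4}\prod_i\int_{B_R}|\nabla v_i|^2|x|^{2-n}$ is nondecreasing \cite{ACF}. By the stability theorem of \cite{AKN}, for $\rho\le1/2$ there are $a_1,a_2\ge0$ and a unit vector $\nu$ with
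$$\int_{B_1\setminus B_\rho}\big(v_1-a_1(x\cdot\nu)^+\big)^2+\big(v_2-a_2(x\cdot\nu)^-\big)^2\le C\log\frac{J(1)}{J(\rho)}\int_{B_1}(v_1^2+v_2^2).$$
For the pair $D_1$, $U^-(\cdot,0)$ we have $0<J(\infty)<\infty$, since both functions are nonconstant and grow at most linearly. We apply the inequality to their dilations with $R\to\infty$, and recall that $\sup_{B_R}U^-(\cdot,0)\ge c_0R$. After a rotation, we find an element of $\mathcal B$ with $U^-(\cdot,0)>0$ in $\{x_n<0\}$. So the compact, dilation invariant family
$$\mathcal B_0:=\{U\in\mathcal B:\ W=0\text{ in }\{x_n\le0\}\}$$
is not empty.

\medskip

{\bf Step 3 - An almost constant slope.} For $U\in\mathcal B_0$ let $a(U)$ be the least $a$ with $U^+\le ax_n^+$ for $t<0$. It is finite by the Phragm\'en--Lindel\"of theorem, and $a_*:=\inf_{\mathcal B_0}a(U)>0$ by \eqref{growth}. Given $\delta>0$, choose an element with $a(U)\le a_*+\delta$, and let $\mathcal B_\delta$ be the closure of the set of its dilations.

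Each $U\in\mathcal B_\delta$ satisfies $a_*\le a(U)\le a_*+\delta$. Hence $D_{2\tau}(x)>(a_*-\delta)x_n$ for some $\tau>0$ and some $x$ with $x_n>0$. This is an open condition on $U$, and it persists when $\tau$ decreases. By compactness and dilation invariance, we can take the same $\tau$ for all $U\in\mathcal B_\delta$, and $|x|\le1$. Since $U$ increases in time, $U(x,t)\ge(a_*-3\delta)x_n$ at this point for $-\tau<t<0$.

The function $(a_*+\delta)x_n-U^+(\cdot,t)$ is nonnegative and superharmonic in $\{x_n>0\}$. By Hopf's lemma it is $O(\delta)$ in $L^1$ on compact subsets. Interior estimates give
$$|\nabla U-a_*e_n|\le C\delta\quad\text{in }\{W\ge1/8n\}\cap\big(B_9\times(-\tau,0)\big).$$
Fix $\sigma\in(1,2)$, and then $\delta$ small. For $h$ small and $|e|\le(1+\sigma)/2$ we obtain
\begin{equation}\label{gap}
U(x+h(\sigma e_n-e),t)\ge U(x,t)+c_1h\quad\text{in }\{W\ge1/4n\}\cap\big(B_8\times(-\tau,0)\big).
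\end{equation}

\medskip

{\bf Step 4 - Enlarging the cone.} Let $P(M)$ be the statement that every $U\in\mathcal B_\delta$ is nondecreasing in all space-time directions $(\sigma e_n-e,M)$ with $|e|\le1$. By \eqref{cone}, $P(3L)$ holds. We claim that $P(M)$ implies $P(M/(1+c))$, with $c>0$ independent of $M\le3L$.

Assume $P(M)$, and let $U_h(x,t):=U(x+h\sigma e_n,t+hM)$ for $-\tau<t<-hM$. We first show that
\begin{equation}\label{bh}
(U+c_3hU^+)(x+he,t)\le U_h(x,t)\qquad\text{for }x\in B_6,\ |e|\le1.
\end{equation}
Fix $t$. The function $G(x):=U_h(x-he,t)-U(x,t)$ is nonnegative, and harmonic in $\Omega:=\{W(\cdot,t)>0\}$. For $x_1\in\Omega\cap B_7$ and $s>0$, the function
$$\frac Gh-c_3\frac{W(\cdot,t)-W(\cdot,t-s)}s-c_2\Big(W(\cdot,t)-\frac{|x-x_1|^2}{2n}\Big)$$
is superharmonic in $\Omega\cap B_1(x_1)$ and nonnegative on $\p\Omega$. If $c_3\ll c_2\ll c_1$, it is also nonnegative on $\p B_1(x_1)$. Indeed, where $W\ge1/4n$ we use \eqref{gap}, and elsewhere the last term contributes at least $c_2/4n$. Evaluating at $x_1$ and letting $s\to0$, we get $G\ge c_3hU^+$ in $B_7$. This is \eqref{bh}.

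By \eqref{growth} there is $x_*\in\overline B_1$ with $W\ge1/3n$ in $B_{2\rho}(x_*)\times(-\tau,0)$, after we fix $\rho$ small and decrease $\tau$. In the annulus $A:=B_4(x_*)\setminus\overline B_\rho(x_*)$ set
$$\varphi:=h(1+\gamma\psi),\qquad\psi:=|x-x_*|^{-n}-3^{-n},\qquad V(x,t):=\sup_{B_{\varphi(x)}(x)}U(\cdot,t).$$
Since $\Delta\psi>0$, the hypothesis of Lemma \ref{supc} holds for $\gamma$ small. Let $\vartheta(t)$ equal $t$ for $t\ge-\tau/2$, equal $t-L\gamma h\max_A\psi$ for $t\le-3\tau/4$, and be affine in between. Define
$$v(x,t):=(V+c_3hV^+)(x,\vartheta(t)).$$
We have $v\le U_h$ in three regions. For $|x-x_*|\ge3$ this follows from \eqref{bh}. For $t\le-3\tau/4$ it follows from \eqref{cone} and \eqref{bh}. For $|x-x_*|\le2\rho$ it follows from \eqref{gap}, if $\gamma$ is small.

Let $u_{r_k}\to U$, and build $v_k$ from $u_{r_k}$ by the same formula. Then $v_k\to v$ a.e.\ by \eqref{cone}, and $1_{\{v_k>0\}}\to1_{\{v>0\}}$ a.e.\ because $T_{r_k}\to T_\infty$. Choose $\gamma$, independent of $h$ and $M$, so that
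$$(1+c_3h)(1-|\nabla\varphi|)^2\ge\vartheta'.$$
Lemma \ref{supc} gives $\p_t1_{\{v_k>0\}}\le\Delta v_k$. On the other hand, $\p_t1_{\{u_{r_k}>0\}}-\Delta u_{r_k}=-r_k\p_t\beta(u_{r_k})$ tends to zero in $L^1$. We apply Lemma \ref{kato} to $v_k$ and the translate of $u_{r_k}$. As test function we take $30-|x|^2$ times a cutoff in $A$ which equals $1$ on $B_3(x_*)\setminus B_{2\rho}(x_*)$. Letting $k\to\infty$ we get $v\le U_h$ a.e.\ in $A\times(-\tau,-hM)$.

Now $\varphi\ge(1+3c)h$ in $A\cap B_{1/2}$ for some $c>0$, and \eqref{gap} applies in $B_\rho(x_*)$. Letting $h\to0$, we find that $U$ is nondecreasing along $(\sigma e_n-e,M)$ for $|e|\le1+3c$, in $B_{1/2}\times(-\tau/2,0)$. Since $\mathcal B_\delta$ is dilation invariant, this holds in all of $\{t<0\}$. These directions include $((1+c)(\sigma e_n-e),M)$ for $|e|\le1$, and the claim follows.

\medskip

{\bf Step 5 - Conclusion.} By iteration $P(0)$ holds, that is, $|\nabla U|\le\sigma\p_nU$ for $U\in\mathcal B_\delta$. Letting $\sigma\to1$, we find $U\in\mathcal B_0$ which depends only on $(x_n,t)$ and is nondecreasing in $x_n$.

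For $x_n<0$ we then have $U^-(x,0)\ge c_0|x_n|$, so $T_\infty>0$ there by Proposition \ref{lip}. For $x_n>0$, \eqref{growth} shows that $T_\infty$ is a negative function of $x_n$. It is strictly decreasing, because $\p_t1_{\{t>T_\infty\}}=\Delta U$ with $U$ locally bounded, which forbids level sets of positive measure. Since $T_{r_k}\to T_\infty$ locally uniformly, $\Gamma$ is $\eps_0$-flat in $B_{r_k}(x_0)$ for $k$ large. Proposition \ref{flat} ends the proof.
\end{proof}

\section{Proof of Theorem \ref{Main2}}

It remains to study the points where $\liminf_{r\to0}b(x_0,r)=0$. In this section constants may depend on $u$. We begin with the blow-ups.

\begin{lem}\label{one}
Let $x_k\in\Sigma\cap\overline B_1$ and $r_k\to0$, with $b(x_k,Kr_k)\to0$ for every $K$. Then a subsequence of $r_k^{-2}w(x_k+r_kx,T(x_k))$ converges locally uniformly to an element of $\mathcal P$.
\end{lem}

\begin{proof}
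Rescale around $(x_k,T(x_k))$ as in Section 6, and call the rescaled functions $u_k,w_k,T_k,g_k$. By Proposition \ref{lip}, along a subsequence $T_k\to T_\infty$ and $u_k^-\to U^-$ in $\R^{n+1}$, where $U^-$ is subharmonic in $x$ and $U^-\le C|t|$. If $t<\inf T_\infty$, then $U^-(\cdot,t)$ is bounded and harmonic, hence constant. If $t>\inf T_\infty$, then by \eqref{growth} it vanishes on a fixed fraction of every large ball. Its averages on these balls tend to its supremum, so it is zero. Thus $\Delta U^-=0$, and the rescalings of $\mu^-$ tend to zero. In other words, $g_k\to0$ in $L^1_{loc}$.

By \eqref{weq} and \eqref{growth}, any limit of $w_k(\cdot,t_k)$ with $t_k\le0$ is a global nonnegative solution of $\Delta W=1_{\{W>0\}}$. Such solutions are convex. If $\{W=0\}$ has interior points, their blow-ups at free boundary points have the form $\frac12((x\cdot\nu)^+)^2$; see \cite{C5}.

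Let $W_0$ be a limit of $w_k(\cdot,0)$. If $\{W_0=0\}$ has empty interior, then $\Delta W_0=1$ and $W_0\in\mathcal P$. Otherwise we multiply $r_k$ by factors tending to zero slowly. We keep $g_k\to0$ and obtain $W_0=\frac12(x_n^+)^2$, after a rotation. Any limit $W$ of $w_k(\cdot,t_k)$ is convex and lies below $W_0$. So it depends only on $x_n$, and equals $\frac12((x_n-s)^+)^2$ for some $s\in[0,\infty]$. By uniform convergence and the lower bound in \eqref{growth}, $\Gamma$ is $\eps_0$-flat in $B_{r_k}(x_k)$ for $k$ large. This contradicts Proposition \ref{flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
{\bf Step 1 - Decay of $u^-$.} For $x_0\in\Sigma\cap\overline B_1$ set
$$\tilde b(x_0,r):=\sup_{r\le R\le1/2}(r/R)^{1/2}\big(b(x_0,R)+R\big).$$
Note that $r\le2\tilde b(x_0,r)^2$. Also, $b(x_0,R)\le\delta^4$ implies $\tilde b(x_0,\delta^2R)\le C\delta$. So Proposition \ref{two} gives $\liminf_{r\to0}\tilde b(x_0,r)=0$.

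Given $\eta>0$, Lemma \ref{one} shows that if $\tilde b(x_0,r)$ is small enough, then the ice at time $t_0$ fills at most a fraction $\eta$ of $B_{2r}(x_0)$. Since $\Delta u^-\ge-C$, we get $b(x_0,r)\le C\eta\,b(x_0,2r)+Cr$. For $\eta$ small this yields
$$\tilde b(x_0,r/2)\le2^{-1/2}\,\tilde b(x_0,r).$$
Hence $\tilde b(x_0,r)\to0$. The convergence is uniform on $\Sigma\cap\overline B_1$, because this set is compact and $\tilde b(\cdot,r)$ is continuous.

By Lemma \ref{one}, the rescalings of $w(\cdot,t_0)$ approach $\mathcal P$ uniformly in $x_0$. The same holds for $w(\cdot,t_0-r^2)$, since $w_t$ is small. Thus the fraction of $Q_r:=B_r(x_0)\times(t_0-r^2,t_0]$ occupied by ice tends to zero. The local maximum principle gives $\sup_{Q_{r/2}}u^-\le o(1)\sup_{Q_r}u^-$. As $u^-$ decreases in time, this proves \eqref{i}. From \eqref{gest} and $g\le C$ we deduce
\begin{equation}\label{gflat}
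\|g\|_{L^n(B_r(x_0))}\le C_Nr^N\quad\text{for every }N.
\end{equation}
In the remaining steps we move $(x_0,t_0)$ to the origin.

\medskip

{\bf Step 2 - Uniqueness of the blow-up.} We use the monotonicity formulas of Weiss and Monneau \cite{W,M,B}. Let $p\in\mathcal P$, let $\psi(x)$ be a cutoff equal to $1$ near $0$, and set
$$V(y,s):=e^s\,[\psi(w-p)](e^{-s/2}y,-e^{-s}),\qquad d\gamma:=e^{-|y|^2/4}dy.$$
Let $Z$ correspond to $\{w=0,\ \psi=1\}$. By \eqref{weq} and \eqref{gflat},
$$V_s=\Delta V-\frac y2\cdot\nabla V+V+1_Z+f,\qquad\|f\|_{L^2(\gamma)}\le Ce^{-s}.$$
Almost everywhere on $Z$ we have $V=-p\le0$ and $V_s=0$. Therefore $E(s):=\int(|\nabla V|^2-V^2)\,d\gamma$ satisfies $E'\le Ce^{-s}$. All limits of $V$ as $s\to\infty$ are harmonic quadratic forms, so $E(\infty)=0$ and $E\ge-Ce^{-s}$. Then
$$\frac d{ds}\int V^2d\gamma=-2E+2\int V(1_Z+f)\,d\gamma\le Ce^{-s}.$$
Taking for $p$ a subsequential blow-up, we get $\int V^2d\gamma\to0$, which gives \eqref{ii}. For singular points near $x_0$, the corresponding integral with the same $p$ is small at one large $s$, and so it stays small. This gives the continuity of $p_{x_0}$ and the uniformity in \eqref{ii}.

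\medskip

{\bf Step 3 - Second differences.} We bound second differences of $w$ from below by a shift in time. Since $g$ may not be differentiable, we shrink the domain along with the increment. Write $z=(x,t)$, and let $e_t$ be the time direction. Denote by $S(h,M)$ the statement
$$2w(z-Mh^2e_t)\le w(z+\zeta)+w(z-\zeta)+h^5\quad\text{for }|z|\le h^{1/50},\ \zeta\in\R^{n+1},\ |\zeta|=h.$$
Let $h_0$ be small and $M_0:=4L/h_0$. By \eqref{cone}, $S(h,M_0)$ holds for $h\in[h_0/2,h_0]$. We claim that for $h\le h_0/2$ and $M\le2M_0$,
\begin{equation}\label{ind}
S(2h,M)\quad\Longrightarrow\quad S(h,M'),\qquad M':=M+M_0^2h^{3/2}.
\end{equation}
The dyadic sum of the increments is at most $CM_0^2h_0^{3/2}\le M_0$. So the claim gives $S(h,2M_0)$ for all $h\le h_0$.

To prove \eqref{ind}, subtract from $w$ the Newtonian potential of $g1_{B_R}$, with $R=4h^{1/50}$, and call the result $\tilde w$. By \eqref{gflat}, $|w-\tilde w|\le h^7$ in $B_R$. There $(\Delta-\p_t)\tilde w\le1$, with equality in the water. Set
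$$v(z):=\tilde w(z+\zeta)+\tilde w(z-\zeta)-2\tilde w(z-M'h^2e_t),\qquad|z|<(2h)^{1/50},$$
and $d:=h^{1/20}$. Near a point with $t-T(x)\ge d$, the space-time derivatives of $\tilde w$ of order $k$ are bounded by $Cd^{-2k}$. At such a point, Taylor's formula and $S(2h,M)$ give
$$D^2\tilde w(z)[\zeta,\zeta]+2Mh^2u(z)\ge-CM_0^2h^4d^{-8}.$$
Expanding $v$ in the same way and using \eqref{nondeg}, we find
$$v(z)\ge c(M'-M)h^2d-CM_0^2h^4d^{-8}\ge0.$$
Where $t-M'h^2\le T(x)$ we have $v\ge-4h^7$, and elsewhere $v$ is supercaloric.

Thus $\Psi:=(-v-h^6)^+$ is bounded, subcaloric, and supported in $\{0\le t-T(x)\le d\}$. This layer fills at most a fraction $K^{-2}$ of any parabolic cylinder of radius $K\sqrt d$. For $K$ large, the value of $\Psi$ at the top center of such a cylinder is at most half of its supremum in the cylinder. Starting from $|z|\le h^{1/50}$ we can repeat this $ch^{-1/200}$ times. We obtain $\Psi(z)\le h^6$, which proves \eqref{ind}.

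\medskip

{\bf Step 4 - The melting time.} For $x$ small take $z=\zeta=(x,T(2x)/2)$, so that $h=|\zeta|$ is comparable to $|x|$. Both points $z\pm\zeta$ lie on $\Gamma$. Hence $w(z-2M_0h^2e_t)\le h^5$. By \eqref{nondeg}, $w\ge c((t-T(x))^+)^2$, so
$$T(2x)\le2T(x)+C|x|^2.$$
By iteration, $T(x)\le2^kT(2^{-k}x)+C|x|^2$ for all $k$. Since $T$ is Lipschitz and $\{T>0\}$ has density zero at the origin, $\limsup_k2^kT(2^{-k}x)\le0$. This proves \eqref{iii}.
\end{proof}

\section{Auxiliary results}

This last section supplies the three lemmas used above and the proof of Proposition \ref{data}. The first lemma is a form of the $L^1$ contraction principle \cite{O,Ca}.

\begin{lem}\label{kato}
Let $v_1,v_2$ be bounded with $\nabla v_i\in L^2$, and set $\chi_1=1_{\{v_1>0\}}$, $\chi_2=1_{\{v_2\ge0\}}$. If $\p_t\chi_1-\Delta v_1\le f_1$ and $\p_t\chi_2-\Delta v_2\ge f_2$ with $f_i\in L^1$, then
$$\p_t(\chi_1-\chi_2)^+-\Delta(v_1-v_2)^+\le|f_1|+|f_2|.$$
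\end{lem}

\begin{proof}
Let $H_j(s):=\min\{js^+,1\}$, let $k\in H^1$ depend only on $x$, and let $\xi\ge0$ be a test function. Note that
$$\big(\chi_1(t)-\chi_1(t-\tau)\big)\big(H_j(v_1(t)-k)-H_j(-k)\big)\ge0.$$
Testing the first inequality with the average of $H_j(v_1-k)\xi$ over $(t,t+\tau)$ and letting $\tau\to0$, we obtain
$$\iint-\chi_1H_j(-k)\xi_t+\nabla v_1\cdot\nabla\big(H_j(v_1-k)\xi\big)\le\iint|f_1|\xi.$$
In the same way, with time variable $s$,
$$\iint-(1-\chi_2)H_j(k)\xi_s-\nabla v_2\cdot\nabla\big(H_j(k-v_2)\xi\big)\le\iint|f_2|\xi.$$
Take $\xi=\xi(x,t,s)$, with $k=v_2(\cdot,s)$ in the first inequality and $k=v_1(\cdot,t)$ in the second. Integrate in the remaining variable, add, drop the nonnegative term containing $H_j'$, and let $j\to\infty$. This gives
$$\iiint-\chi_1(t)(1-\chi_2(s))(\xi_t+\xi_s)-(v_1(t)-v_2(s))^+\Delta\xi\le\iiint(|f_1|+|f_2|)\xi.$$
We conclude by letting $\xi$ concentrate on $\{t=s\}$.
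\end{proof}

Next we put Caffarelli's computation for variable radii \cite{C3} in weak form.

\begin{lem}\label{supc}
Let $u_r$ be a rescaling as in Section 6, with $r$ small. Let $\varphi$ be smooth in an open set $A\subset B_5$, with $0<\varphi<1/2$, $|\nabla\varphi|\le1/2$ and $\varphi\Delta\varphi\ge C(n)|\nabla\varphi|^2$. Then $V(x,t):=\sup_{B_{\varphi(x)}(x)}u_r(\cdot,t)$ has $\nabla V\in L^2_{loc}$, and for $\eta\ge0$
$$\Delta(V+\eta V^+)\ge(1+\eta)(1-|\nabla\varphi|)^2\,\p_t1_{\{V>0\}}\quad\text{in }A\times(-7L,0).$$
\end{lem}

\begin{proof}
Let $H_j$ be smooth and nondecreasing, equal to $0$ for $s\le0$ and to $1$ for $s\ge1/j$. Let $\beta_j\to\beta$ be smooth, with $\beta_j'\ge\kappa$ and $\beta_j=\beta$ for $s\le0$. Solve
$$\p_t\big(r\beta_j(u_j)+H_j(u_j)\big)=\Delta u_j\quad\text{in }B_6\times(-7L,0),$$
with the values of $u_r$ on the parabolic boundary. Then $u_j\to u_r$ in $L^1$, see \cite{F}. For a short time $u_j=u_r<0$, so comparison with time translates gives $\p_tu_j\ge0$. Hence $\Delta u_j\ge\p_tH_j(u_j)\ge0$.

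The sup-convolution $V_j$ of $u_j$ is locally semiconvex. At a point $(x,t)$ of twice differentiability, the supremum is attained at some $y=x+\varphi(x)\nu_0$ with $|\nu_0|=1$. There $\nabla u_j(y)=|\nabla u_j(y)|\nu_0$ and $\p_tV_j=\p_tu_j(y)$. Let $\lambda:=|\nu_0+\nabla\varphi(x)|$, and let $O$ be a rotation with $O(\nu_0+\nabla\varphi(x))=\lambda\nu_0$ and $|O-I|\le C|\nabla\varphi|$. The range of $\lambda O-I-\nu_0\otimes\nabla\varphi$ is orthogonal to $\nu_0$. So $\nu_0$ extends to a smooth unit field $\nu$ such that $\Phi:=\mathrm{id}+\varphi\nu$ has $D\Phi(x)=\lambda O$, and $\varphi|D\nu|\le C|\nabla\varphi|$ at $x$. Since $u_j\circ\Phi$ touches $V_j$ from below at $x$,
$$\Delta V_j\ge\lambda^2\Delta u_j(y)+|\nabla u_j(y)|\big(\Delta\varphi-\varphi|D\nu|^2\big)\ge(1-|\nabla\varphi|)^2\p_tH_j(V_j).$$
By semiconvexity this holds in the sense of distributions. It also holds for $\Delta V_j^+$, since the right side vanishes on $\{V_j\le0\}$.

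The functions $u_j(\cdot,t)$ are subharmonic and $u_r$ is continuous, so along a subsequence $V_j\to V$ a.e. The set $\{V=0\}$ is a graph over $A$, hence null, and we can pass to the limit. Finally, $\nabla V\in L^2_{loc}$ because $V$ is bounded and subharmonic in $x$.
\end{proof}

\begin{lem}\label{harm}
Fix $K,N$ and let $\eps$ be small. Let $V\ge0$ be subharmonic in $B_{\eps^{-2}}$. Assume that $V$ vanishes where $x_n<-K\eps(1+|x|)^{9/8}$ and is harmonic where $x_n>K\eps(1+|x|)^{9/8}$. Then in $B_2$,
$$\text{either}\quad V\le\eps^N\|V\|_{L^1(B_{\eps^{-2}})},\qquad\text{or}\quad|V-V(e_n)x_n^+|\le C(n,K)\,\eps V(e_n).$$
\end{lem}

\begin{proof}
Let $S(r):=\sup_{B_r}V$. If $S(2r)\ge2^{4N}S(r)$ for all dyadic $r\in[\eps^{-3/2},\eps^{-2}/4]$, the first alternative holds. Otherwise, let $r_1$ be a radius where this fails. By compactness, $V(r_1x)/S(r_1)$ is uniformly close in $B_1$ to a positive harmonic function of the half-ball which vanishes on $\{x_n=0\}$, extended by zero. By Hopf's lemma, the excess
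$$E(r):=\inf_{a>0}\frac1{ar}\sup_{B_r}|V-ax_n^+|$$
is less than a small dimensional constant at $r_2=c(N)r_1$.

Suppose $E(r)$ is small, and normalize so that $a=1$ and the radius is $1$. Let $\omega=CK\eps r^{1/8}$ be the width of the strip after this normalization. A barrier gives $V\le C\omega$ in $B_{3/4}\cap\{x_n\le\omega\}$. Thus $V-(x_n-\omega)$ is harmonic in $B_{3/4}\cap\{x_n>\omega\}$, is $O(E(r)+\omega)$ there, and is $O(\omega)$ on the flat boundary. Boundary estimates for harmonic functions give, for a small $\lambda=\lambda(n)$,
$$E(\lambda r)\le\lambda^{3/4}E(r)+C\eps r^{1/8}.$$
Iterating from $r_2$, we get $E(2)\le Cr_2^{-3/4}+C\eps\le C\eps$, which is the second alternative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{data}]
Let $h=\beta(u)+\chi$ be the enthalpy and $h_0$ its initial value. Extend $u_0$ smoothly across $\p D$. The hypotheses give $c|\nabla h_0|\le\Delta u_0$ as measures near $\overline D$, for some $c>0$. Hence $u_0(x+cte)$, $|e|\le1$, is a subsolution of \eqref{weak} for short times. It lies below $u$ on $\p D$ if $c$ is small. By comparison,
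$$h_0(x+c\tau e)\le h(x,\tau)\quad\text{for $\tau$ small.}$$
Taking $e=0$ and comparing again, we see that $h$ is nondecreasing in time.

Let $D'\Subset D$ be smooth and contain $\{u_0\le0\}$, and fix $t_*>0$. Near $\p D'\times[0,t_*]$ the function $u$ is positive and caloric, and $u_t>0$ by the strong maximum principle. So $u(x+c'\tau e,t)\le u(x,t+\tau)$ there, for some $c'\in(0,c]$ and all small $\tau$. By comparison this holds in $D'\times(0,t_*)$, which gives $c'|\nabla u|\le u_t$.

Finally, suppose that $u$ vanishes in an open cylinder. Then $u\le0$ below it, and $\Delta u\ge\kappa u_t$. The strong maximum principle gives $u_0=0$ on an open set, a contradiction.
\end{proof}

\begin{thebibliography}{ACS2}

\bibitem[AKN]{AKN} M. Allen, D. Kriventsov, R. Neumayer, \emph{Rectifiability and uniqueness of blow-ups for points with positive Alt--Caffarelli--Friedman limit}, arXiv:2210.03552.

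\bibitem[ACF]{ACF} H. W. Alt, L. Caffarelli, A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984).

\bibitem[ACS1]{ACS1} I. Athanasopoulos, L. Caffarelli, S. Salsa, \emph{Regularity of the free boundary in parabolic phase-transition problems}, Acta Math. 176 (1996).

\bibitem[ACS2]{ACS2} I. Athanasopoulos, L. Caffarelli, S. Salsa, \emph{Phase transition problems of parabolic type: flat free boundaries are smooth}, Comm. Pure Appl. Math. 51 (1998).

\bibitem[B]{B} A. Blanchet, \emph{On the singular set of the parabolic obstacle problem}, J. Differential Equations 231 (2006).

\bibitem[C1]{C1} L. Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. 139 (1977).

\bibitem[C2]{C2} L. Caffarelli, \emph{Some aspects of the one-phase Stefan problem}, Indiana Univ. Math. J. 27 (1978).

\bibitem[C3]{C3} L. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries. Part I}, Rev. Mat. Iberoamericana 3 (1987).

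\bibitem[C4]{C4} L. Caffarelli, \emph{A monotonicity formula for heat functions in disjoint domains}, in Boundary value problems for partial differential equations and applications, Masson, 1993.

\bibitem[C5]{C5} L. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).

\bibitem[CE]{CE} L. Caffarelli, L. C. Evans, \emph{Continuity of the temperature in the two-phase Stefan problem}, Arch. Rational Mech. Anal. 81 (1983).

\bibitem[CRS]{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem[CS]{CS} L. Caffarelli, S. Salsa, \emph{A geometric approach to free boundary problems}, Amer. Math. Soc., 2005.

\bibitem[Ca]{Ca} J. Carrillo, \emph{Entropy solutions for nonlinear degenerate problems}, Arch. Ration. Mech. Anal. 147 (1999).

\bibitem[CG]{CG} H. Chang-Lara, N. Guillen, \emph{From the free boundary condition for Hele-Shaw to a fractional parabolic equation}, arXiv:1605.07591.

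\bibitem[CK]{CK} S. Choi, I. Kim, \emph{Two phase Stefan-type problem: regularization near initial data by phase dynamics}, arXiv:1012.1277.

\bibitem[DFS]{DFS} D. De Silva, N. Forcillo, O. Savin, \emph{Perturbative estimates for the one-phase Stefan problem}, Calc. Var. Partial Differential Equations 60 (2021).

\bibitem[EP]{EP} A. Edquist, A. Petrosyan, \emph{A parabolic almost monotonicity formula}, Math. Ann. 341 (2008).

\bibitem[FGJ]{FGJ} F. Ferrari, D. Giovagnoli, D. Jesus, \emph{A transmission problem arising from the two-phase Stefan problem}, arXiv:2608.24734.

\bibitem[FRS]{FRS} A. Figalli, X. Ros-Oton, J. Serra, \emph{The singular set in the Stefan problem}, J. Amer. Math. Soc. 37 (2024).

\bibitem[F]{F} A. Friedman, \emph{The Stefan problem in several space variables}, Trans. Amer. Math. Soc. 133 (1968).

\bibitem[KKV]{KKV} C. Kienzler, H. Koch, J. L. V\'azquez, \emph{Flatness implies smoothness for solutions of the porous medium equation}, Calc. Var. Partial Differential Equations 57 (2018).

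\bibitem[K]{K} H. Koch, \emph{Classical solutions to phase transition problems are smooth}, Comm. Partial Differential Equations 23 (1998).

\bibitem[KW]{KW} D. Kriventsov, G. S. Weiss, \emph{A complete classification of singularities for radial solutions of the Stefan problem}, arXiv:2610.05434.

\bibitem[M]{M} R. Monneau, \emph{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. 13 (2003).

\bibitem[N]{N} R. H. Nochetto, \emph{A class of non-degenerate two-phase Stefan problems in several space variables}, Comm. Partial Differential Equations 12 (1987).

\bibitem[O]{O} F. Otto, \emph{$L^1$-contraction and uniqueness for quasilinear elliptic-parabolic equations}, J. Differential Equations 131 (1996).

\bibitem[W]{W} G. S. Weiss, \emph{Self-similar blow-up and Hausdorff dimension estimates for a class of parabolic free boundary problems}, SIAM J. Math. Anal. 30 (1999).

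\bibitem[Wh]{Wh} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).

\end{thebibliography}

\end{document}
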